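\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{fact}{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\renewcommand\labelenumi{\textup{\alph{enumi})}}

\newcommand\Z{\mathbb{Z}}
\newcommand\Pp{\mathbb{P}}
\newcommand\Qq{\mathbb{Q}}
\newcommand\Ee{\mathbb{E}}
\newcommand\Cinf{\mathcal{C}_\infty}
\newcommand\Fcal{\mathcal{F}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The Liouville theorem for long-range percolation]{The Liouville theorem for long-range percolation and for stationary environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An irreducible random walk on $\Z^d$ has only constant bounded harmonic functions, however heavy the tails of its step distribution $\mu$. We study what remains of this in a random environment. For supercritical long-range percolation with a kernel $\mu$ bounded by some negative power of $|x|$, we show that the infinite cluster has the Liouville property if, and only if, $\sum_n n^{-1}\mu\{|x|\le e^{\eps n}\}^n=\infty$ for every $\eps>0$. In particular, if $\mu(x)\asymp|x|^{-d}(\log|x|)^{-\gamma}$, then the cluster has non-constant bounded harmonic functions, and the walk on it has positive speed, exactly when $1<\gamma<2$. For general stationary environments on abelian groups we prove a Liouville theorem assuming only that the environment and the first step have finite mutual information.
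\end{abstract}

\subjclass[2020]{\emph{Primary:} 60K35; 60K37. \emph{Secondary:} 31C05, 60J50, 94A17.}
\keywords{Liouville property; Choquet--Deny theorem; long-range percolation; random environment; entropy; speed}

\maketitle

\noindent
Let $\mu$ be a probability measure on $\Z^d$ whose support generates $\Z^d$. The Liouville theorem of Blackwell \cite{Bl} and Choquet \& Deny \cite{CD} reads
\begin{gather}\label{eq:cd}
    u\in\ell^\infty(\Z^d)\quad\&\quad u(x)=\sum_z u(x+z)\mu(z)\ \text{ for all }x
    \quad\implies\quad u\equiv\text{const}.
\end{gather}
No moment or entropy condition is needed. A natural random version of this setting is long-range percolation: one joins $x$ and $y$ by an edge with probability $1-e^{-\beta\mu(x-y)}$ and considers harmonic functions on the infinite cluster.

Berger \cite{Be} asked whether the cluster has non-constant bounded harmonic functions when $\mu(x)\asymp|x|^{-s}$, $d<s<2d$. Benjamini \& Curien \cite{BC} showed that it has none, by combining the subexponential growth of the cluster with the entropy method \cite{KV,Ka}; see also \cite{BDKY}. The growth argument is not available at $s=d$. Indeed, Trapman \cite{Tr} proved that the cluster grows exponentially if $\mu(x)=c|x|^{-d}\log^{-\gamma}(1+|x|)$, $\gamma>1$. As far as we know, it has remained open whether a long-range percolation cluster in $\Z^d$ can fail to have the Liouville property. Whether percolation preserves zero speed on locally finite Cayley graphs is a related problem of Benjamini, Lyons \& Schramm \cite{BLS}, which we do not address.

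We show that the Liouville property can fail, even on $\Z$, and we give a necessary and sufficient condition for it (Theorem~\ref{th:main}). The condition applies to every kernel with $\mu(x)=O(|x|^{-\delta})$ for some $\delta>0$, hence to every radially non-increasing kernel, and it does not depend on $\beta>\beta_c$. Before that, we prove a general positive result (Theorem~\ref{th:info}). It contains both \eqref{eq:cd} and the finite entropy case, and it covers bounded stationary perturbations of an arbitrary step distribution.

\begin{notation}
We write $|x|$ for the maximum norm and $\#A$ for cardinality, and $f\asymp g$ means that $f/g$ stays between two positive constants for large arguments. Entropy, relative entropy and mutual information are denoted by $H$, $D(\cdot\,\|\,\cdot)$ and $I(\cdot\,;\cdot)$; see \cite{Gr} for their properties. The constants $c,C>0$ depend only on the model and may change from line to line.
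\end{notation}

\section{The Liouville theorem for stationary environments}\label{sec:1}

Let $G$ be a second countable, locally compact abelian group, acting by measurable shifts $\tau_x$ on a standard Borel space $\Omega$. Let $\pi_\omega(dz)$ be a probability kernel from $\Omega$ to $G$. The \textbf{random walk in the environment} $\omega$ has law $P_\omega$. It starts at $X_0=0$ and, given the past, its step $\xi_{n+1}=X_{n+1}-X_n$ has distribution $\pi_{\omega_n}$, where $\omega_n:=\tau_{X_n}\omega$. A bounded Borel function $u$ is \textbf{$\omega$-harmonic} if
\begin{gather*}
    u(x)=\int_G u(x+z)\,\pi_{\tau_x\omega}(dz)\quad\text{for all }x\in G.
\end{gather*}
A probability measure $\Qq$ on $\Omega$ is \textbf{stationary} if it is invariant for the Markov chain $(\omega_n)$. We do not assume reversibility. We also write $\Qq$ for the joint law of $\omega$ and the walk, and we set
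\begin{gather*}
    \bar\pi:=\int\pi_\omega\,\Qq(d\omega),\qquad
    I_0:=I(\xi_1;\omega)=\int D(\pi_\omega\,\|\,\bar\pi)\,\Qq(d\omega).
\end{gather*}

\begin{theorem}[Liouville property under finite information]\label{th:info}
Let $\Qq$ be stationary and $I_0<\infty$. For $\Qq$-almost every $\omega$, every bounded $\omega$-harmonic function $u$ satisfies $u(X_n)=u(0)$ for all $n$, $P_\omega$-almost surely.
\end{theorem}

For countable $G$, this says that $u$ is constant on the set of points which the walk can reach. As in the Hewitt--Savage proof of \eqref{eq:cd}, we use the fact that $X_n$ does not depend on the order of the steps. Tail $\sigma$-fields of sums of stationary sequences are also studied in \cite{BH}.

\begin{proof}
Since $I_0<\infty$, there is a jointly measurable $f$ with $\pi_\omega(dz)=f(\omega,z)\,\bar\pi(dz)$ for almost all $\omega$, and $\log f(\omega,\xi_1)$ is integrable with mean $I_0$. Every $\omega_k$ has law $\Qq$. Hence $(\omega,\xi_1,\dots,\xi_n)$ has density $\prod_{k=1}^n f(\omega_{k-1},\xi_k)$ with respect to $\Qq\otimes\bar\pi^{\otimes n}$.

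Fix a finite Borel partition of $G$ and let $B_1,\dots,B_r$ be its cells of positive $\bar\pi$-measure. Let $\eta_k$ be the index of the cell containing $\xi_k$. Choose a version $g_n(\omega,x;j)$ of $\Qq(\eta_1=j\mid\omega,X_n=x)$ which is a probability vector in $j$ for \emph{every} $(\omega,x)$. Set
\begin{gather*}
    W:=\prod_{k=1}^n\frac{g_{n-k+1}(\omega_{k-1},X_n-X_{k-1};\eta_k)}{\bar\pi(B_{\eta_k})\,f(\omega_{k-1},\xi_k)}.
\end{gather*}
We claim that $\Ee_\Qq W\le(n+1)^r$. Put $x_k:=z_1+\dots+z_k$. After cancelling the density, we see that $\Ee_\Qq W$ is at most the $\Qq$-average of
\begin{gather}\label{eq:words}
    \sum_{j_1,\dots,j_n=1}^r\ \int_{G^n}\ \prod_{k=1}^n g_{n-k+1}(\tau_{x_{k-1}}\omega,\,x_n-x_{k-1};\,j_k)\ \prod_{k=1}^n\bar\pi(dz_k\mid B_{j_k}).
\end{gather}
All these integrals can be realized on one probability space. Take independent random variables $Z_{j,i}$ with laws $\bar\pi(\cdot\mid B_j)$, and put $z_k=Z_{j,i}$ if $j_k$ is the $i$-th occurrence of the letter $j$ in the word $j_1\dots j_n$. Fix the $Z_{j,i}$. Then $x_{k-1}$ depends only on $j_1,\dots,j_{k-1}$. Since $G$ is abelian, $x_n$ depends only on how often each letter occurs.

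Consider the words with prescribed letter counts, and freeze $x_n$ at their common endpoint. If we extend the sum to all words and sum successively over $j_n,j_{n-1},\dots,j_1$, we get $1$. There are at most $(n+1)^r$ choices of the counts, so \eqref{eq:words} is at most $(n+1)^r$, as claimed.

By stationarity, $(\omega_{k-1},X_n-X_{k-1},\eta_k)$ has the same law as $(\omega,X_{n-k+1},\eta_1)$. Jensen's inequality therefore gives
\begin{gather*}
    \sum_{k=1}^n\big[H(\eta_1)-H(\eta_1\mid\omega,X_k)\big]-nI_0=\Ee_\Qq\log W\le r\log(n+1).
\end{gather*}
The expression in brackets equals $I(\eta_1;\omega)+\int I_\omega(\eta_1;X_k)\,\Qq(d\omega)$, where $I_\omega$ is the mutual information under $P_\omega$. Dividing by $n$ and letting $n\to\infty$, we obtain
\begin{gather}\label{eq:gap}
    \int\inf_{k\ge1} I_\omega(\eta_1;X_k)\,\Qq(d\omega)\le I_0-I(\eta_1;\omega).
\end{gather}

Now take a refining sequence of partitions which generates the Borel $\sigma$-field. Along this sequence the left-hand side of \eqref{eq:gap} is non-decreasing, while the right-hand side tends to $0$. So the left-hand side vanishes for each of these partitions. By the Markov property, $I_\omega(\eta_1;\mathcal T)\le I_\omega(\eta_1;X_k)$ for all $k$, where $\mathcal T$ is the tail $\sigma$-field of $(X_n)$. Thus, for all $\omega$ in a set $\Omega_0$ of full measure, $X_1$ and $\mathcal T$ are independent under $P_\omega$.

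If $\omega\in\Omega_0$ and $u$ is bounded and $\omega$-harmonic, martingale convergence yields
\begin{gather*}
    u(X_1)=E_\omega\big[\lim_n u(X_n)\mid X_1\big]=E_\omega\big[\lim_n u(X_n)\big]=u(0)\quad P_\omega\text{-a.s.}
\end{gather*}
For almost every $\omega$, all $\omega_n$ lie in $\Omega_0$, $P_\omega$-almost surely. Since $u(X_n+\cdot)$ is $\omega_n$-harmonic, we get $u(X_{n+1})=u(X_n)$ for all $n$.
\end{proof}

\begin{example}\label{ex:info}
The condition $I_0<\infty$ holds in each of the following cases.
\begin{enumerate}
\item The kernel $\pi_\omega$ does not depend on $\omega$. This is the Choquet--Deny theorem.
\item The group is countable and $H(\bar\pi)<\infty$, because $I_0\le H(\bar\pi)$. This is the setting of the classical entropy method.
\item There are a probability measure $\nu$ and a constant $\Lambda$ with $\pi_\omega\le\Lambda\nu$ for all $\omega$. \emph{Indeed:}
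\begin{gather*}
    I_0\le I_0+D(\bar\pi\,\|\,\nu)=\int D(\pi_\omega\,\|\,\nu)\,\Qq(d\omega)\le\log\Lambda.
\end{gather*}
This applies to the equation
\begin{gather*}
    \int_{\mathbb R^d}\big(u(x+z)-u(x)\big)\,a(\tau_x\omega,z)\,\nu(dz)=0,
\end{gather*}
where $\omega$ has a shift-invariant law, $1\le a(\omega,z)=a(\tau_z\omega,-z)\le\Lambda$, and $\nu$ is symmetric. Weighting the law of $\omega$ by $\int a(\omega,z)\,\nu(dz)$ gives a stationary measure. The measure $\nu$ may be singular and need not have any moments.
\end{enumerate}
\end{example}

\section{The Liouville theorem for long-range percolation}\label{sec:2}

From now on, $\mu$ is a symmetric probability measure on $\Z^d\setminus\{0\}$ whose support generates $\Z^d$. We set
\begin{gather*}
    T(t):=\mu\{|x|>e^t\}.
\end{gather*}
In \textbf{long-range percolation}, each pair $\{x,y\}$ is an open edge with probability $1-e^{-\beta\mu(x-y)}$, independently of the others. We denote the configuration by $\omega$. Throughout, $\beta$ exceeds the critical value $\beta_c$, so there is almost surely a unique infinite cluster $\Cinf$ \cite{AKN,GKN}. It has the \textbf{Liouville property} if every bounded function on $\Cinf$ which equals, at each vertex, its average over the neighbours is constant.

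Let $\Pp$ be the joint law of $\omega$ and the simple random walk $(X_n)_{n\ge0}$ on the cluster of $X_0=0$; the walk stays put if $0$ is isolated. We write $p_n(x,y)$ for its transition probabilities and $\dist$ for the graph distance. Let $\Qq$ be the probability measure whose density with respect to $\Pp$ is proportional to $\deg(0)\mathbf 1_{\{0\in\Cinf\}}$. By the Cauchy--Schwarz inequality,
\begin{gather}\label{eq:cs}
    \Qq(E)\le C\,\Pp(E)^{1/2}\quad\text{for every event }E.
\end{gather}
Under $\Qq$, we let $(X_{-n})_{n\ge0}$ be a second walk from $0$, independent of the first given $\omega$. The following is standard.

\begin{fact}
Under $\Qq$, the pair $(\omega,(X_n)_{n\in\Z})$, seen from the position of the walker, is stationary and ergodic for the time shift, and it is invariant under time reversal.
\end{fact}

For stationarity see \cite[Sections 2.2 and 5.2]{BC}. An invariant event of the stationary Markov chain $(\tau_{X_n}\omega)$ is, up to null sets, a property of $\omega$ which is preserved when the origin moves within $\Cinf$. Since $\Cinf$ is unique, it agrees on $\{0\in\Cinf\}$ with a translation invariant event, and so it is trivial.

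Our main result concerns kernels satisfying
\begin{gather}\label{eq:poly}
    \mu(x)\le C|x|^{-\delta}\quad\text{for some }\delta>0\text{ and all }x\ne0.
\end{gather}

\begin{theorem}[Liouville property for long-range percolation]\label{th:main}
Let $\beta>\beta_c$ and assume \eqref{eq:poly}. The following are equivalent:
\begin{enumerate}
\item $\Cinf$ has the Liouville property almost surely;
\item $\lim_n n^{-1}\dist(0,X_n)=0$, $\Qq$-almost surely;
\item $\liminf_n n^{-1}\log(1+|X_n|)=0$, $\Qq$-almost surely;
\item $\displaystyle\sum_{n=1}^\infty\frac1n\,\mu\big\{|x|\le e^{\eps n}\big\}^n=\infty$ for every $\eps>0$.
\end{enumerate}
If they fail, then almost surely the walk on $\Cinf$ has positive speed and the space of bounded harmonic functions on $\Cinf$ is infinite-dimensional. Condition \textup{d)} implies the other three without \eqref{eq:poly}.
\end{theorem}

The $n$-th power in d) is the probability that none of $n$ independent jumps exceeds $e^{\eps n}$; series of a similar type govern the lower envelope of partial maxima \cite{Kl}. Informally, the walk can only move within a box of volume $e^{O(\eps n)}$ during such a stretch of time, and so it forgets most of the choices that it makes there. The series decides whether these stretches cover the time axis.

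Before the proof, we put d) into dyadic form and look at some examples. Set
\begin{gather*}
    \Sigma(a,\lambda):=\sum_{k=0}^\infty\exp\big(-a2^k\,T(\lambda2^k)\big),\qquad a,\lambda>0.
\end{gather*}

\begin{lemma}\label{le:series}
If \textup{d)} holds, then $\Sigma(a,\lambda)=\infty$ for all $a,\lambda>0$. If \textup{d)} fails, then for every $a>0$ there is some $\lambda>0$ with $\Sigma(a,\lambda)<\infty$, and $tT(t)\to\infty$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We have $e^{-2x}\le1-x\le e^{-x}$ for $0\le x\le\frac12$. Hence, for large $k$ and $2^k\le n<2^{k+1}$,
\begin{gather*}
    \exp\big(-4\cdot2^kT(\eps2^k)\big)\le\big(1-T(\eps n)\big)^n\le\exp\big(-2^kT(2\eps2^k)\big).
\end{gather*}
So d) implies $\Sigma(1,\lambda)=\infty$ for all $\lambda$, and its failure implies $\Sigma(4,\lambda)<\infty$ for some $\lambda$. The series $\Sigma(a,\lambda)$ and $\Sigma(a/2,\lambda/2)$ differ by a shift of the index, and $\Sigma$ is monotone in $a$. This gives the assertions for all $a$. Finally, convergence forces $2^kT(\lambda2^k)\to\infty$, and $T$ is monotone.
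\end{proof}

\begin{example}\label{ex:log}
In both examples we take $\mu(x)>0$ for all $x\neq0$. Then $\beta_c<\infty$; for $d=1$ see \cite{NS}.
\begin{enumerate}
\item Let $\mu(x)\asymp|x|^{-d}(\log|x|)^{-\gamma}$ with $\gamma>1$. Then $T(t)\asymp t^{1-\gamma}$, so $\Cinf$ has the Liouville property if, and only if, $\gamma\ge2$. Both cases therefore occur among the exponentially growing clusters of \cite{Tr}.
\item Let $\mu(x)\asymp|x|^{-d}(\log|x|)^{-2}(\log\log\log|x|)^{\alpha}$. Then $2^kT(\lambda2^k)\asymp\lambda^{-1}(\log k)^\alpha$, with constants independent of $\lambda$. The Liouville property holds if, and only if, $\alpha<1$.
\end{enumerate}
\end{example}

\begin{remark}\label{re:sharp}
The walk on $\Cinf$ fits into Section~\ref{sec:1}, with $\pi_\omega$ uniform on the neighbours of $0$. By Harris' inequality, $c\mu\le\bar\pi\le C\mu$. Since $I_0=H(\bar\pi)-\Ee_\Qq\log\deg(0)$, we have $I_0<\infty$ exactly when $H(\mu)<\infty$. In Example~\ref{ex:log}\,a) this means $\gamma>2$. The case $\gamma<2$ shows that the hypothesis of Theorem~\ref{th:info} cannot be weakened to $\pi_\omega\ll\bar\pi$. The case $\gamma=2$ shows that it is not necessary.

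Condition \eqref{eq:poly} cannot be dropped from Theorem~\ref{th:main}. On $\Z^2$, let $\mu$ charge the four unit vectors and give mass $ck^{-2}$ to the points $\pm(2^{k^3},0)$, $k\ge1$. Then $T(t)\asymp t^{-1/3}$, so d) fails, but $H(\mu)<\infty$, so a) holds. We do not have a necessary and sufficient condition that includes such irregular kernels.
\end{remark}

We use the entropy criterion in the following form, see \cite[Lemma 5.1, Theorem 6.2]{CL} and \cite[Theorem 3.2]{BC}.

\begin{theorem}[Benjamini--Curien; Carrasco Piaggio--Lessa]\label{th:entropy}
Consider an ergodic stationary random graph whose balls $B(r)$ about the root satisfy $\liminf_r r^{-1}\Ee\log\#B(r)<\infty$. The limits
\begin{gather*}
    h=\lim_n-\frac1n\log p_n(X_0,X_n),\qquad v=\lim_n\frac1n\dist(X_0,X_n)
\end{gather*}
exist almost surely and are constant, and $h=0$ if, and only if, $v=0$. If $h=0$, the graph almost surely has the Liouville property. If $h>0$, its space of bounded harmonic functions is almost surely infinite-dimensional.
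\end{theorem}

Counting paths gives $\Ee_\Pp\#B(r)\le\sum_{l\le r}\beta^l$. By the Jensen and Cauchy--Schwarz inequalities, $\Ee_\Qq\log\#B(r)\le2\log\Ee_\Qq(\#B(r))^{1/2}\le Cr$. So Theorem~\ref{th:entropy} applies under $\Qq$. It remains to show that d) implies $h=0$ and c), and that the failure of d) implies $v>0$ and the failure of c).

For both parts we generate the cluster along with the walk. Let $\Pi_t$ and $U_t$, $t=0,1,\dots$, be independent, where $\Pi_t$ is a Poisson point process on $\Z^d$ with intensity $\beta\mu$ and $U_t$ is uniform on $(0,1)$. Put $\Fcal_t:=\sigma(\Pi_s,U_s\mid s\le t)$. A time $t$ is \textbf{fresh} if $X_t\notin\{X_0,\dots,X_{t-1}\}$. Step $t$ of the \textbf{exploration} is as follows.
\begin{itemize}
\item If $t$ is fresh, then for each vertex $y$ not yet visited we declare $\{X_t,y\}$ open if $y-X_t\in\Pi_t$, and closed otherwise. If $t$ is not fresh, $\Pi_t$ is not used.
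\item All pairs containing $X_t$ are now decided. We list the open edges at $X_t$ from the newest to the oldest, breaking ties by the lexicographic order of their increments. The walk follows edge number $\lceil U_t\deg(X_t)\rceil$.
\end{itemize}
Pairs which are never decided are sampled independently. The resulting law is $\Pp$.

Fix $\eps>0$ and an integer $k_0$. Call a dyadic time interval $J=[i2^k,(i+1)2^k)$ \textbf{tame} if $k\ge k_0$ and all points of $\Pi_t$, $t\in J$, have norm at most $\exp(\eps2^k)$. Let $Y_k$ be the fraction of the times in $[0,2^k)$ which lie in no tame subinterval of $[0,2^k)$.

\begin{lemma}\label{le:cover}
If \textup{d)} holds, then $\Ee_\Pp Y_k\to0$, and almost surely $[0,2^k)$ is tame for some $k$.
\end{lemma}

\begin{proof}
Let $b_k$ be the probability that $[0,2^k)$ is tame. For $k\ge k_0$ it equals $\exp(-\beta2^kT(\eps2^k))$, so $\sum_k b_k^2=\infty$ by Lemma~\ref{le:series}. Write $y_k:=\Ee_\Pp Y_k$.

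For $1\le r\le k$, split $[0,2^k)$ into $2^r$ dyadic intervals, and let $\bar Y$ be the average of the corresponding independent copies of $Y_{k-r}$. Then $Y_k\le\bar Y$, so $y_k$ decreases to a limit $y\ge0$. Moreover, $Y_k=0$ if $[0,2^k)$ is tame, and the variance of $\bar Y$ is at most $2^{-r}$. Therefore
\begin{gather*}
    y_{k-r}-y_k\ge\Ee_\Pp\big[\bar Y;\ [0,2^k)\text{ is tame}\big]\ge yb_k-2^{-r/2}.
\end{gather*}
The left-hand side is non-negative, and its sum over $k\ge r$ is at most $r$. Hence at most $r+r2^{r/2}$ indices $k$ satisfy $yb_k>2^{1-r/2}$. Grouping the indices according to the least such $r$, we find
\begin{gather*}
    \sum_k(yb_k)^2\le\sum_{r\ge1}\big(r+r2^{r/2}\big)\,2^{3-r}<\infty.
\end{gather*}
This forces $y=0$. By the symmetry of the dyadic tree, every time in $[0,2^k)$ is uncovered with the same probability $y_k$. The second assertion follows by considering the time $0$.
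\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}: sufficiency of \textup{d)}]
Fix $\eps>0$. If $[0,2^k)$ is tame, then $|X_{2^k}|\le2^k\exp(\eps2^k)$. Since $k_0$ and $\eps$ are arbitrary, Lemma~\ref{le:cover} gives c).

To show $h=0$, call a vector of norm at most $2^j\exp(\eps2^j)$ a \emph{hop of level $j$}. Choose $k_0$ so large that $\eps2^{k_0}\ge1$ and that there are at most $\exp(2d\eps2^j)$ hops of each level $j\ge k_0$. Let $N=2^k$. Consider sequences of at most $2\eps N$ moves from the origin, where
\begin{itemize}
\item each move either follows an open edge or is a hop of some level $j\ge k_0$;
\item the edges followed are distinct, and the levels of the hops satisfy $\sum2^j\le N$.
\end{itemize}
Let $A=A(\omega)$ be the set of their endpoints. Distinct edges are independent, and an edge with increment $z$ is open with probability at most $\beta\mu(z)$. Giving each hop of level $j$ the weight $\exp(-(2d+1)\eps2^j)$, we get
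\begin{gather}\label{eq:count}
    \Ee_\Pp\#A\le e^{(2d+1)\eps N}\sum_{l\le2\eps N}\Big(\beta+\sum_{j\ge k_0}e^{-\eps2^j}\Big)^l\le e^{K\eps N},
\end{gather}
where $K:=2d+3+2\log(1+\beta)$. Here we used that the sum over $j$ is less than $1$.

Next, we show that $X_N\in A$ whenever $Y_k\le\eps$. Go backwards from $X_N$, always passing to the vertex from which the current one was first entered. This gives an open path $0=x_0,\dots,x_l=X_N$ whose vertices are first visited at times $t_0<\dots<t_l\le N$. The pair $\{x_i,x_{i+1}\}$ is decided at time $t_i$, so $x_{i+1}-x_i\in\Pi_{t_i}$. The steps for which $t_i$ lies in a given maximal tame subinterval of $[0,N)$, of length $2^j$, are consecutive and add up to a hop of level $j$. The maximal tame subintervals are disjoint, so there are at most $2^{-k_0}N\le\eps N$ of them. At most $Y_kN\le\eps N$ steps remain. Thus $X_N\in A$.

By \eqref{eq:count} and Lemma~\ref{le:cover},
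\begin{gather*}
    \Pp\big(p_N(0,X_N)\le e^{-(K+1)\eps N}\big)\le\Pp(Y_k>\eps)+e^{-(K+1)\eps N}\,\Ee_\Pp\#A\xrightarrow[k\to\infty]{}0.
\end{gather*}
The same holds for $\Qq$ by \eqref{eq:cs}. Hence $h\le(K+1)\eps$, and $\eps$ was arbitrary.
\end{proof}

\section{Positive speed}\label{sec:3}

In this section we assume that \eqref{eq:poly} holds and that d) fails. We prove in turn that the cluster is transient, that the past and the future of the walk separate exponentially fast in $\Z^d$, and that this rules out efficient shortcuts. Exceptionally large jumps are also the source of non-trivial boundaries in the construction of Frisch, Hartman, Tamuz \& Vahidi Ferdowsi \cite{FHTV} on non-abelian groups.

For $\mu(x)\asymp|x|^{-s}$ with $d<s<2d$ and $d\le2$, transience is due to Berger \cite{Be}. We have no pointwise lower bound on $\mu$, so we give a direct proof by sprinkling.

\begin{lemma}\label{le:transient}
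The cluster $\Cinf$ is almost surely transient.
\end{lemma}

\begin{proof}
For a finite set $B$, \eqref{eq:poly} gives $\mu(\Z^d\setminus B)\ge T(t)-C\,\#B\,e^{-\delta t}$. Take $t=2\delta^{-1}\log\#B$ and use Lemma~\ref{le:series}. Enlarging $B$ if it is small, we obtain
\begin{gather}\label{eq:avoid}
    \mu(\Z^d\setminus B)\ge\frac{c}{\log(2+\#B)}\quad\text{for every finite }B\subset\Z^d.
\end{gather}

Write $\omega$ as the union of independent configurations $\omega'$ and $\omega''$ with parameters $\beta'\in(\beta_c,\beta)$ and $\beta-\beta'$. Let $\theta>0$ be the probability that the $\omega'$-cluster of $0$ is infinite. Given a finite set $S$ and an integer $M$, call a vertex $y$ \emph{$(S,M)$-good} if, with probability at least $\theta/2$, it belongs to an $\omega'$-connected set of $M$ vertices disjoint from $S$.

Let $K_y$ consist of the first $M$ vertices of the $\omega'$-cluster of $y$ in a translation covariant breadth-first search, or of the whole cluster if it is smaller. Then $\sum_y\Pp(K_y\cap S\ne\emptyset)\le M\,\#S$. If $y$ is not good, its term in this sum exceeds $\theta/2$. Hence
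\begin{gather}\label{eq:good}
    \text{at most $2M\,\#S/\theta$ vertices are not $(S,M)$-good.}
\end{gather}

We now build a binary tree of disjoint connected \emph{blocks}. The generations are numbered $k_1,k_1+1,\dots$, and a block of generation $k$ has $k^3$ vertices. At each stage, $S$ is the set of all vertices found so far. We first explore the $\omega'$-cluster of $0$ until we have found $k_1^3$ vertices. This yields the first block with probability at least $\theta$.

Given the blocks of generation $k$, we test their vertices one at a time. To test $x$, we check whether it has an $\omega''$-edge to an $(S,(k+1)^3)$-good vertex. If so, we take the first such vertex in a fixed order and explore its $\omega'$-cluster in $\Z^d\setminus S$, stopping as soon as $(k+1)^3$ vertices are found. If this number is reached, the test succeeds and produces a block. In any case, the vertices found are added to $S$. The first two blocks produced from a given block are its children.

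No $\omega'$-pair with both ends outside $S$ has been examined before a test, and neither has any $\omega''$-pair joining an untested vertex of $S$ to the complement of $S$. While generation $k$ is tested, $\#S\le k_1^3+\sum_{j\le k}2^jj^3(j+1)^3\le C3^k$. By \eqref{eq:avoid} and \eqref{eq:good}, each test succeeds with conditional probability at least $c/k$, where $c$ does not depend on $k_1$. Given the first block, the probability that some block has fewer than two children is therefore at most
\begin{gather*}
    \sum_{k\ge k_1}2^{k}\cdot2\,(1-c/k)^{\lfloor k^3/2\rfloor},
\end{gather*}
which is less than $1$ for large $k_1$.

If every block has two children, send a unit flow from $0$ along spanning trees of the blocks, dividing it equally between the children. Its energy is at most $\sum_{k\ge k_1}2^{k_1-k}(k^3+1)<\infty$. By the flow criterion \cite[Chapter 2]{LP}, $\Cinf$ is transient with positive probability. This event is translation invariant, so it has probability one.
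\end{proof}

The next lemma is the main step. Its proof uses a regeneration argument of the kind familiar from random walks on Galton--Watson trees \cite{LPP}.

\begin{lemma}\label{le:separate}
There is some $\eps>0$ such that, $\Qq$-almost surely,
\begin{gather*}
    |X_j-X_i|>e^{\eps(j-i)}\quad\text{for all but finitely many pairs }i\le0\le j.
\end{gather*}
\end{lemma}

\begin{proof}
\emph{Choice of the constants.} Attach to the origin one extra edge, leading to a new vertex $\dagger$. Let $\sigma\in\{1,2,\dots,\infty\}$ be the number of steps that the walk from $0$ takes to reach $\dagger$. By Lemma~\ref{le:transient}, $\rho:=\Pp(\sigma=\infty)>0$, and there is an integer $\Delta$ such that
\begin{gather*}
    3\kappa:=\Qq\big(X_0\notin\{X_{-1},X_{-2},\dots\},\ \deg(X_0)\le\Delta\big)>0.
\end{gather*}
Put $a:=\beta e^{-\beta}/(\Delta+1)$. By Lemma~\ref{le:series}, we can choose $\lambda>0$ with $\Sigma(a\rho\kappa,\lambda)<\infty$. Set $\eps:=\delta\lambda/(8d)$.

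\medskip\noindent
\emph{Reduction to dyadic windows.} For $m=2^k$, consider the events
\begin{align*}
    E_m&:=\big\{\text{at least $2\kappa m$ times $t\in[2m,3m)$ are fresh and have $\deg(X_t)\le\Delta$}\big\},\\
    F_m&:=\big\{|X_j-X_i|\le e^{4\eps m}\text{ for some }i\in[0,2m],\ j\in[3m,4m]\big\}.
\end{align*}
It is enough to show that
\begin{gather}\label{eq:summable}
    \sum_k\Qq(E_{2^k}\cap F_{2^k})<\infty.
\end{gather}
Indeed, shift both events so that they refer to the time window $[-2m,2m]$. By the ergodic theorem, the shifted event $E_m$ almost surely occurs for all large $m$. By \eqref{eq:summable} and the Borel--Cantelli lemma, the shifted event $F_m$ then occurs for only finitely many $k$. Given $i\le0<j$ with $j\ge|i|$, choose $m$ with $m\le j<2m$. Then $i\ge-2m$ and $j-i\le4m$, which proves the assertion for these pairs. The other pairs are handled by time reversal.

\medskip\noindent
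\emph{Restarting the exploration.} We work with the exploration of Section~\ref{sec:2}. For each $t$, run a new exploration with the data $(\Pi_s,U_s)_{s>t}$. It starts at the origin, which carries the extra edge to $\dagger$ as its oldest edge, and it stops on reaching $\dagger$, after $\sigma_t$ steps. This \emph{restarted exploration} is independent of $\Fcal_t$, and $\sigma_t$ has the same law as $\sigma$.

Let $V_t$ consist of $0$ and the endpoints of all edges opened before time $t$ in the original exploration. It contains $X_0,\dots,X_t$. Let $V_t'\subset\Z^d$ be the corresponding set for the first $2m\wedge\sigma_t$ steps of the restarted exploration. Call $\Pi_t$ \emph{long} if it consists of a single point $\zeta_t$ and $|\zeta_t|>e^{\lambda m}$. Let $R_m$ be the event that, for some $t\in[2m,3m)$ with $\Pi_t$ long,
\begin{gather*}
    |X_t+\zeta_t+y'-y|\le e^{4\eps m}\quad\text{for some }y\in V_t,\ y'\in V_t'.
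\end{gather*}
The three objects $(X_t,V_t)$, $\Pi_t$ and $V_t'$ are independent, and both sets have mean cardinality at most $1+3\beta m$. By \eqref{eq:poly},
\begin{gather}\label{eq:collision}
    \Pp(R_m)\le Cm^3e^{4d\eps m}e^{-\delta\lambda m}=Cm^3e^{-\delta\lambda m/2}.
\end{gather}

Call $t\in[2m,3m)$ an \emph{opportunity} if it is fresh and at most $\Delta$ edges at $X_t$ were opened before time $t$. This is an $\Fcal_{t-1}$-measurable condition, and on $E_m$ there are at least $2\kappa m$ opportunities. An opportunity is an \emph{attempt} if $\Pi_t$ is long and $U_t\le1/(\Delta+1)$. Given $\Fcal_{t-1}$, this has probability $aT(\lambda m)$.

Suppose that $R_m$ does not occur and that $t$ is an attempt. Then $V_t$ and $X_t+\zeta_t+V_t'$ are disjoint. In particular, the edge $\{X_t,X_t+\zeta_t\}$ is opened at time $t$. It is the newest of at most $\Delta+1$ edges at $X_t$, so the walk follows it. By disjointness and induction on the number of steps, the exploration then agrees for $2m\wedge\sigma_t$ steps with the restarted one, translated by $X_t+\zeta_t$ and with $X_t$ in the role of $\dagger$. If $\sigma_t>2m$, it follows that $X_j\in X_t+\zeta_t+V_t'$ for $t<j\le4m$, while $X_i\in V_t$ for $i\le t$. This excludes $F_m$. Thus
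\begin{gather}\label{eq:return}
    \text{on $F_m\setminus R_m$, every attempt $t$ has $\sigma_t\le2m$.}
\end{gather}

\medskip\noindent
\emph{Counting attempts.} Recursively, call an opportunity \emph{free} if it does not lie in $(t,t+\sigma_t]$ for any earlier free attempt $t$. Whether $s$ is a free opportunity is again $\Fcal_{s-1}$-measurable. The free attempts $t_1<t_2<\cdots$ are stopping times, with $t_l=\infty$ if there are fewer than $l$ of them. By \eqref{eq:return}, on $(E_m\cap F_m)\setminus R_m$ one of the following events occurs:
\begin{align*}
    G_m&:=\big\{t_l<\infty\text{ and }\kappa m2^{-l}<\sigma_{t_l}\le2m\text{ for some }l\ge1\big\},\\
    G_m'&:=\big\{\text{there are at least $\kappa m$ free opportunities}\big\}.
\end{align*}
Indeed, if $G_m$ fails, the intervals $(t_l,t_l+\sigma_{t_l}]$ contain at most $\kappa m$ times in total.

Given $\Fcal_{t_l}$ and $t_l<\infty$, the variable $\sigma_{t_l}$ has the law of $\sigma$. If it is infinite, there is no further free opportunity. Hence $\Pp(t_l<\infty\mid\Fcal_0)\le(1-\rho)^{l-1}$, and
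\begin{align*}
    \sum_k\Pp(G_{2^k}\mid\Fcal_0)
    &\le\sum_{l\ge1}(1-\rho)^{l-1}\sum_k\Pp\big(\kappa2^{k-l}<\sigma\le2^{k+1}\big)\\
    &\le\sum_{l\ge1}(1-\rho)^{l-1}\big(l+2+\log_2(1/\kappa)\big)<\infty.
\end{align*}
Similarly, each free opportunity $t$ is an attempt with $\sigma_t=\infty$ with conditional probability $a\rho T(\lambda m)$, and in that case it is the last one. Therefore
\begin{gather*}
    \sum_k\Pp(G'_{2^k}\mid\Fcal_0)\le\sum_k\big(1-a\rho T(\lambda2^k)\big)^{\kappa2^k-1}\le C\,\Sigma(a\rho\kappa,\lambda)<\infty.
\end{gather*}
These two bounds are deterministic. The density of $\Qq$ is at most $C\deg(0)$, which is integrable and $\Fcal_0$-measurable. So $\sum_k\Qq(G_{2^k}\cup G'_{2^k})<\infty$. By \eqref{eq:cs} and \eqref{eq:collision}, also $\sum_k\Qq(R_{2^k})<\infty$. This proves \eqref{eq:summable}.
\end{proof}

For $i\le j$, let $\ell(i,j)\in\{0,1,\dots,\infty\}$ be the least length of an open path from $X_i$ to $X_j$ which uses none of the edges crossed by the walk between the times $i$ and $j$.

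\begin{lemma}\label{le:detour}
There is some $\vartheta>0$ such that, $\Qq$-almost surely, $\ell(i,j)>\vartheta(j-i)$ for all but finitely many pairs $i\le0\le j$.
\end{lemma}

\begin{proof}
Under $\Pp$, condition on $(X_0,\dots,X_n)=(x_0,\dots,x_n)$. The edges of this trajectory are open. The conditional law of the other pairs has density proportional to $\prod_{t<n}\deg(x_t)^{-1}$ with respect to the product measure, and this is a decreasing function of the configuration. By Harris' inequality, a self-avoiding path made of such pairs, with increments $z_1,\dots,z_l$, is open with conditional probability at most $\prod_i\beta\mu(z_i)$.

If $l$ vectors add up to $x\ne0$, one of them has norm at least $|x|/l$. So \eqref{eq:poly} gives $\mu^{*l}(x)\le Cl^{1+\delta}|x|^{-\delta}$. With $\eps$ from Lemma~\ref{le:separate} and $0<\vartheta\le1$, we obtain
\begin{align*}
    \Pp\big(|X_n|>e^{\eps n},\ \ell(0,n)\le\vartheta n\big)
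    &\le\sup_{|x|>e^{\eps n}}\ \sum_{1\le l\le\vartheta n}\beta^l\mu^{*l}(x)\\
    &\le Cn^{2+\delta}(1+\beta)^{\vartheta n}e^{-\delta\eps n}.
\end{align*}
For small $\vartheta$ this decays exponentially in $n$, and by \eqref{eq:cs} so does the $\Qq$-probability. There are $n+1$ pairs $i\le0\le j$ with $j-i=n$. The claim now follows from stationarity, the Borel--Cantelli lemma and Lemma~\ref{le:separate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}: necessity of \textup{d)}]
Assume that d) fails. Lemma~\ref{le:separate} with $i=0$ shows that c) fails. By Theorem~\ref{th:entropy}, it remains to prove $v>0$.

For a fixed integer $L$, call a time $t$ \emph{regular} if
\begin{gather*}
    j-i\le L+\ell(i,j)/\vartheta\quad\text{for all }i\le t\le j.
\end{gather*}
By Lemma~\ref{le:detour}, we can choose $L$ so that $0$ is regular with $\Qq$-probability $r>0$. By the ergodic theorem, $[0,N]$ contains $(r+o(1))N$ regular times.

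Take a shortest open path from $X_0$ to $X_N$, of length $g=\dist(0,X_N)$. It consists of at most $g$ edges which the walk crosses during $[0,N]$, alternating with at most $g+1$ stretches, possibly of length zero, which contain no such edge. Each edge of the first kind leads from $X_s$ to $X_{s\pm1}$, for suitable times in $[0,N]$. Hence there are times $s_0=0,s_1,\dots,s_q=N$ in $[0,N]$, not necessarily increasing, with $q\le2g+1$ and the following property: for each $i$, either $|s_{i+1}-s_i|=1$, or $X_{s_i}$ and $X_{s_{i+1}}$ are the ends of one of the stretches. Each stretch is used once.

The closed intervals with endpoints $s_i$ and $s_{i+1}$ cover $[0,N]$. If such an interval belongs to a stretch of length $l$ and contains a regular time, then it has at most $L+1+l/\vartheta$ elements. The lengths of the stretches add up to at most $g$. Counting the regular times, we get
\begin{gather*}
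    (r+o(1))N\le(2g+1)(L+2)+g/\vartheta.
\end{gather*}
Letting $N\to\infty$ gives $v\ge r/(2L+4+\vartheta^{-1})>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKN} M.~Aizenman, H.~Kesten, C.M.~Newman: Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. \emph{Comm. Math. Phys.} \textbf{111} (1987), 505--531.

\bibitem{BC} I.~Benjamini, N.~Curien: Ergodic theory on stationary random graphs. \emph{Electron. J. Probab.} \textbf{17} (2012). arXiv:1011.2526.

\bibitem{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, A.~Yadin: Disorder, entropy and harmonic functions. \emph{Ann. Probab.} \textbf{43} (2015), 2332--2373.

\bibitem{BLS} I.~Benjamini, R.~Lyons, O.~Schramm: Percolation perturbations in potential theory and random walks. In: \emph{Random Walks and Discrete Potential Theory (Cortona, 1997)}. Cambridge University Press, 1999, 56--84.

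\bibitem{BH} H.C.P.~Berbee, W.Th.F.~den Hollander: Tail triviality for sums of stationary random variables. \emph{Ann. Probab.} \textbf{17} (1989), 1635--1645.

\bibitem{Be} N.~Berger: Transience, recurrence and critical behavior for long-range percolation. \emph{Comm. Math. Phys.} \textbf{226} (2002), 531--558.

\bibitem{Bl} D.~Blackwell: On transient Markov processes with a countable number of states and stationary transition probabilities. \emph{Ann. Math. Statist.} \textbf{26} (1955), 654--658.

\bibitem{CL} M.~Carrasco Piaggio, P.~Lessa: Equivalence of zero entropy and the Liouville property for stationary random graphs. \emph{Electron. J. Probab.} \textbf{21} (2016). arXiv:1510.04244.

\bibitem{CD} G.~Choquet, J.~Deny: Sur l'\'equation de convolution $\mu=\mu*\sigma$. \emph{C. R. Acad. Sci. Paris} \textbf{250} (1960), 799--801.

\bibitem{FHTV} J.~Frisch, Y.~Hartman, O.~Tamuz, P.~Vahidi Ferdowsi: Choquet--Deny groups and the infinite conjugacy class property. \emph{Ann. of Math.} \textbf{190} (2019), 307--320.

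\bibitem{GKN} A.~Gandolfi, M.S.~Keane, C.M.~Newman: Uniqueness of the infinite component in a random graph with applications to percolation and spin glasses. \emph{Probab. Theory Related Fields} \textbf{92} (1992), 511--527.

\bibitem{Gr} R.M.~Gray: \emph{Entropy and Information Theory}, 2nd ed. Springer, 2011.

\bibitem{Ka} V.A.~Kaimanovich: Boundary and entropy of random walks in random environment. In: \emph{Probability Theory and Mathematical Statistics, Vol.~I (Vilnius, 1989)}. Mokslas, 1990, 573--579.

\bibitem{KV} V.A.~Kaimanovich, A.M.~Vershik: Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} \textbf{11} (1983), 457--490.

\bibitem{Kl} M.J.~Klass: The Robbins--Siegmund series criterion for partial maxima. \emph{Ann. Probab.} \textbf{13} (1985), 1369--1370.

\bibitem{LPP} R.~Lyons, R.~Pemantle, Y.~Peres: Biased random walks on Galton--Watson trees. \emph{Probab. Theory Related Fields} \textbf{106} (1996), 249--264.

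\bibitem{LP} R.~Lyons, Y.~Peres: \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{NS} C.M.~Newman, L.S.~Schulman: One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\le2$. \emph{Comm. Math. Phys.} \textbf{104} (1986), 547--571.

\bibitem{Tr} P.~Trapman: The growth of the infinite long-range percolation cluster. \emph{Ann. Probab.} \textbf{38} (2010), 1583--1608.

\end{thebibliography}
\end{document}
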